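\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{q}[thm]{Question}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\let\le\leqslant
\let\ge\geqslant
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Irreducibility of critical orbit relations]{Irreducibility of critical orbit relations for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n,d\ge 2$, we prove that the degree-$d$ endomorphisms of $\P^n$ having a critical point of any prescribed tail length and period form an irreducible hypersurface. This settles the analogue of Milnor's irreducibility problem in every higher dimension. We also prove that a very general member of each such hypersurface has exactly one preperiodic critical point.
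\end{abstract}

\maketitle

\section{Introduction}

Let $\End^n_d$ be the variety of endomorphisms of $\P^n$ of degree $d\ge2$ over $\C$, and write $C_f$ for the critical locus of $f\in\End^n_d$. A point $P$ has \emph{type} $\tau=(m,s)$ if $f^m(P)$ is the first periodic point in its orbit and has exact period $s$. Put
\[
Z_\tau=\{(f,P)\in\End^n_d\times\P^n : P\in C_f\text{ and $P$ has type $\tau$}\},
\]
and let $Y_\tau$ be the Zariski closure of the image of $Z_\tau$ in $\End^n_d$.

When $n\ge2$, post-critically finite maps are not Zariski dense, by a theorem of Gauthier, Taflin, and Vigny \cite[Theorem B]{GTV}. Olechnowicz \cite{O} proposed a weaker condition, that $C_f$ be \emph{dynamically improper}, which holds whenever $C_f$ is irreducible and contains a preperiodic point. He proved that the maps with a critical point of period dividing $s$ form a hypersurface $Y_s$, and that these hypersurfaces are distinct as $s$ runs over the primes exceeding $n$. Their union is therefore Zariski dense, which answered a question of Ingram. His argument does not determine the components of $Y_s$.

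In dimension 1 the problem of finding the components goes back to Milnor \cite{M93,M09}, who asked whether the curves of quadratic rational maps, and of cubic polynomials, with a critical point of given period are irreducible. Arfeux and Kiwi \cite{AK} proved this for cubic polynomials. Buff, Epstein, and Koch \cite{BEK} treated prefixed critical points in both families, and Ramadas \cite{R} deduced the periodic quadratic case from the conjectural irreducibility of Gleason polynomials over $\Q$. In higher dimension, irreducibility is known when the marked points are \emph{not} required to be critical: see Fakhruddin \cite{F14} for one preperiodic point and Gorbovickis--Taflin \cite{GT} for several periodic points. We know of no earlier result for critical orbits of unbounded length in a fixed degree.

We solve the problem in all dimensions above 1, for all degrees and all types.

\begin{mainthm}
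Let $n\ge2$ and $d\ge2$, and let $\tau$ be any type. Then $Z_\tau$ is irreducible, and $Y_\tau$ is an irreducible hypersurface in $\End^n_d$. A very general member of $Y_\tau$ has exactly one preperiodic critical point. In particular, the $Y_\tau$ are pairwise distinct and $Z_\tau\to Y_\tau$ is birational.
\end{mainthm}

Thus the maps with a preperiodic critical point form a union of irreducible hypersurfaces, exactly one for each type, and $Y_s=\bigcup_{t\mid s}Y_{(0,t)}$ is the decomposition of $Y_s$ into components. A proper closed subset of $\End^n_d$ contains only finitely many $Y_\tau$, so \emph{every} infinite set of types gives a Zariski dense set of maps. Since $Z_\tau$ and $Y_\tau$ are defined over $\Q$, they are irreducible over any algebraically closed field of characteristic 0.

The proof has three steps. First, we intersect a component of $Z_\tau$ with linear families of maps, degenerate ones included, and find a skew product over $\P^{n-1}$ in its closure. Second, Kummer theory shows that the critical relation in the fibres is irreducible as soon as the orbit in the base has the full type $\tau$. Third, if the base orbit is too short, we lengthen it by exchanging the roles of base and fibre. The last two steps need a base of positive dimension, so the method says nothing about $n=1$.

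The use of product maps and of monodromy in one coordinate at a time comes from \cite{F14}. Changing itineraries along loops of escaping parameters is an idea familiar from \cite{BDK} and \cite{AK}, and roots of Gleason polynomials serve as base points in \cite{R}.

Our first step breaks down for two critical orbits, because the degenerate maps in our linear families then have too small a codimension. We ask:

\begin{q}
For $n\ge2$, is the variety of maps with two marked critical points of prescribed types, lying in distinct grand orbits, irreducible?
\end{q}

We also leave open the question \cite[Question 1.1]{O} of whether every dynamically improper hypersurface contains a preperiodic point.

\section{Types}

Write $(m',s')\le(m,s)$ if $m'\le m$ and $s'\mid s$. Thus $f^{m+s}(P)=f^m(P)$ if and only if $P$ has type at most $(m,s)$. Any two types $\sigma,\rho$ have a least upper bound $\sigma\vee\rho$. We put $|(m,s)|=m+s$, the size of an orbit of that type. The type of an eventually periodic sequence is its type under the shift. The \emph{multipliers} of a cycle are the eigenvalues of the derivative of its return map.

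We rely on two known results.

\begin{propn}[{Fakhruddin \cite[Lemma 2.2, Proposition 3.3, Corollary 3.5, \S4]{F14}}]\label{fak}
Let $k\ge1$ and $d\ge2$. The scheme $\{(g,P)\in\End^k_d\times\P^k: g^{m+s}(P)=g^m(P)\}$ is finite and flat over $\End^k_d$. It has exactly one irreducible component for each $\sigma\le(m,s)$, namely the closure of the locus where $P$ has type $\sigma$. A very general $g$ has no preperiodic critical point.
\end{propn}

\begin{propn}[{Gleason; see \cite[\S4]{F14}}]\label{gleason}
Let $g_c(w)=w^d+c$ and $t\ge1$. Then $g_c^t(0)$, as a polynomial in $c$, has simple roots.
\end{propn}

We also use the classical fact that if $0$ is strictly preperiodic under $w^d+c$, then its cycle is repelling.

The type of a critical point can drop in a limit. The next result lists cases in which it does not. A \emph{fold point} of a map is a point where it takes the form $(u,t)\mapsto(u,t^2)$, with $(u,t)\in\C^{n-1}\times\C$, in suitable local coordinates on the source and target.

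\begin{propn}\label{local}
Let $(f_i,P_i)\to(f,P)$ in $\End^n_d\times\P^n$, with $(f_i,P_i)\in Z_{(m,s)}$. Let $(m_0,s_0)\le(m,s)$ be the type of $P$, and suppose that no multiplier of its cycle is a root of unity.
\begin{enumerate}[(a)]
\item We have $s_0=s$.
\item If the cycle avoids $C_f$, then $m_0=m$.
\item If $P$ is periodic, $0$ is a simple multiplier, and $P$ is a fold point of $f^s$, then $m=0$.
\end{enumerate}
\end{propn}

\begin{proof}
(a) The point $f^m(P)$ is a nondegenerate fixed point of both $f^s$ and $f^{s_0}$. So for large $i$ the map $f_i^s$ has a unique fixed point near it, and that point is fixed by $f_i^{s_0}$.

(b) For large $i$, the map $f_i^{m-m_0}$ is injective on a fixed neighbourhood of $f^{m_0}(P)$. The points $f_i^{m_0+s}(P_i)$ and $f_i^{m_0}(P_i)$ lie there and have the same image, so they are equal.

(c) Let $\varphi=f_i^s$. Choose local coordinates $(u,t)\in\C^{n-1}\times\C$, converging as $i\to\infty$ and centred at the fixed point of $\varphi$ near $P$, in which
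\[
\varphi(u,t)=(Au,\mu t)+O(\|(u,t)\|^2).
\]
Here $A$ tends to an invertible matrix and $\mu\to0$. The coefficient $\nu$ of $t^2$ in the last component has a nonzero limit, by the fold hypothesis. Put $(u_j,t_j)=\varphi^j(P_i)$. These points tend to $0$ as $i\to\infty$, and $(u_k,t_k)=0$ for a fixed $k\ge1$.

We have $u_j=O(t_j^2)$ by descending induction. Indeed, if this holds for $j+1$, then $u_{j+1}=o(\|(u_j,t_j)\|^2)$, and so $Au_j=O(\|(u_j,t_j)\|^2)$. It follows that
\[
t_{j+1}=\mu t_j+\nu t_j^2+O(t_j^3),\qquad \mu=-2\nu t_0+O(t_0^2),
\]
the second equation because $P_i$ is critical. If $t_0\ne0$ for infinitely many $i$, then along these $t_1\sim-\nu t_0^2$ and $t_{j+1}\sim\mu t_j$ for $j\ge1$, contradicting $t_k=0$. So $P_i$ is fixed by $\varphi$ for large $i$.
\end{proof}

\section{Examples}

From now on, fix $n,d\ge2$ and $\tau=(m,s)$. The proof is built from the following two families.

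\begin{eg}\label{horseshoe}
Let $(\gamma_j)$ range over a compact subset of $(\C^\times)^{m+s}$, and consider the system
\begin{equation}\label{eq:horse}
z_j^d-\gamma_j=\delta z_{j+1}\quad(0\le j<m+s),\qquad z_{m+s}=z_m.
\end{equation}
For small $\delta\ne0$, the implicit function theorem gives one nondegenerate solution near each choice of $d$th roots of the $\gamma_j$. There are no others, since a solution is determined by $z_0$, which satisfies an equation of degree $d^{m+s}$.

When every $\gamma_j$ is $1$, the solutions are the orbits of type at most $\tau$ under $h(z)=(z^d-1)/\delta$. They correspond bijectively to the sequences of $d$th roots of unity of type at most $\tau$, which we call their \emph{itineraries}. This bijection takes $h$ to the shift, so it preserves types. All these orbits avoid $0$, and their cycles are repelling.
\end{eg}

\begin{eg}\label{skew}
Write points of $\C^{n+1}$ as $(x',w)$, where $x'=(x_0,\dots,x_{n-1})$ and $w=x_n$. A \emph{base of type} $\sigma\le\tau$ is a triple $(G,X_0,\ell)$ as follows. The map $G$ is a homogeneous lift of an element of $\End^{n-1}_d$. The point $[X_0]\in\P^{n-1}$ has type $\sigma$, and $X_0$ is scaled so that the vectors $X_j=G^j(X_0)$ satisfy $X_{m+s}=X_m$. Finally, $\ell$ is a linear form with $\ell(X_0)=1$.

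A base is \emph{standard} if $G$ is the homogenization of $h\times\dots\times h$, the form $\ell$ is the homogenizing variable, and $X_0=(1,p_1,\dots,p_{n-1})$ with $p_2,\dots,p_{n-1}$ fixed by $h$. By Example \ref{horseshoe} there are standard bases of every type $\sigma\le\tau$.

Fix a base and a constant $\beta$, with $\beta=0$ if $d=2$. Let $B$ be the space of degree-$d$ forms in $x'$ vanishing at $X_0$. For $(b,c)\in B\times\C$, put
\begin{equation}\label{eq:family}
F_{b,c}=(G,Q),\qquad Q(x',w)=w^d+\beta\ell^{d-2}w^2+c\ell^d+b.
\end{equation}
This lifts an endomorphism of $\P^n$ for which $[X_0:0]$ is critical. The orbit of $(X_0,0)$ is $(X_j,w_j)$, where $w_0=0$ and $w_{j+1}=Q(X_j,w_j)$. For $j\ge1$, the polynomial $w_j\in\C[B][c]$ is monic of degree $d^{j-1}$ in $c$. So $[X_0:0]$ has type at most $\tau$ exactly where
\[
\Gamma:=w_{m+s}-w_m
\]
vanishes, and $\Gamma$ is monic of degree $d^{m+s-1}$ in $c$. For an irreducible component $D$ of $\{\Gamma=0\}$, we write $\Gamma_D$ for its monic equation.
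\end{eg}

If $\sigma=(0,1)$, then $\Gamma$ does not involve $b$ and splits into linear factors. We will see that if $\sigma=\tau$, then $\Gamma$ is irreducible.

\section{Main Theorem: Reduction step}

We split the Main Theorem into two statements.

\begin{thm}\label{thm1}
The variety $Z_\tau$ is irreducible of dimension $\dim\End^n_d-1$.
\end{thm}

\begin{thm}\label{thm2}
A very general $f\in Y_\tau$ has exactly one preperiodic critical point.
\end{thm}

Since $Z_\tau\to\End^n_d$ has finite fibres, the remaining assertions follow from these. Theorem \ref{thm2} is proved in \S\ref{sec:general}. Here we reduce Theorem \ref{thm1} to three lemmas.

Let $V$ be the vector space of \emph{all} $(n+1)$-tuples of degree-$d$ forms in $n+1$ variables. Put
\[
\E=\{(F,X,e)\in V\times\C^{n+1}\times\C^{n+1}: X\wedge e\ne0,\ DF(X)e=0\}.
\]
This is a vector bundle over the variety of independent pairs $(X,e)$, so it is smooth and irreducible. Let $W\subset\E$ be the closed subset where $F^{m+s}(X)\wedge F^m(X)=0$. Let $W^\circ\subset W$ be the open subset where $F$ defines a morphism and $[X]$ has type exactly $\tau$.

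If $F$ defines a morphism, then $DF(X)X=d\cdot F(X)\ne0$, so a nonzero vector in $\ker DF(X)$ is independent of $X$. Hence $W^\circ$ surjects onto $Z_\tau$, and it suffices to show that only one irreducible component of $W$ meets $W^\circ$.

Throughout, $\X$ denotes such a component. It is invariant under the connected groups that preserve $W$, in particular under conjugation by $\GL_{n+1}$ and under rescaling $F$ or $e$.

\begin{propn}\label{slice}
Let $\iota:S\to\E$ be a morphism from an irreducible variety, and suppose that $\iota^{-1}(W)$ has codimension at least $n$. Then $\iota^{-1}(\X)$ is a union of irreducible components of $\iota^{-1}(W)$, each of codimension $n$.
\end{propn}

\begin{proof}
The set $W$ is the locus where a $2\times(n+1)$ matrix has rank at most $1$, so $\X$ has codimension at most $n$. Since $\E$ is smooth, the graph of $\iota$ is locally cut out in $S\times\E$ by $\dim\E$ equations. Intersecting it with $S\times\X$ shows that every component of $\iota^{-1}(\X)$ has codimension at most $n$.
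\end{proof}

Let $e_n=(0,\dots,0,1)$.

\begin{defn}
A \emph{marked skew product} is a point $(F,(X_0,0),e_n)$ of $\E$ such that $F=(G(x'),Q(x',w))$, where $G$ lifts an element of $\End^{n-1}_d$ and $Q$ is monic of degree $d$ in $w$. Its \emph{base type} is the type of $[X_0]$ under $G$.

We say $\X$ \emph{lies over} $\sigma\le\tau$ if, for every marked skew product of base type $\sigma$ and every linear form $\ell$ with $\ell(X_0)=1$, adding a suitable multiple of $\ell^d$ to $Q$ gives a point of $\X$.
\end{defn}

We regard the maps \eqref{eq:family} as marked skew products. Suppose $\X$ lies over $\sigma$, and take any base of type $\sigma$ and any $\beta$. The pairs $(b,c)$ with $F_{b,c}\in\X$ form a closed subset of $\{\Gamma=0\}$ that surjects onto $B$. Therefore
\begin{equation}\label{eq:contains}
\X\text{ contains an irreducible component $D$ of }\{\Gamma=0\}.
\end{equation}

\begin{lem}\label{lem1}
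The component $\X$ lies over some type.
\end{lem}

\begin{lem}\label{lem2}
For a base of type $\sigma$, every component $D$ of $\{\Gamma=0\}$ satisfies $\deg_c\Gamma_D\ge d^{|\sigma|-1}$.
\end{lem}

\begin{lem}\label{lem3}
If $\sigma$ is maximal among the types over which $\X$ lies, then $\sigma=\tau$.
\end{lem}

These are proved in Sections \ref{sec:linear}, \ref{sec:kummer}, and \ref{sec:monodromy}.

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a standard base of type $\tau$ and take $\beta=0$. By Lemma \ref{lem2}, $\Gamma$ is irreducible. The points of $\{\Gamma=0\}$ belong to $W^\circ$, so $Z_\tau\ne\varnothing$. By Lemmas \ref{lem1} and \ref{lem3} and \eqref{eq:contains}, every component of $W$ that meets $W^\circ$ contains all of $\{\Gamma=0\}$.

Choose a point of $\{\Gamma=0\}$ where $\partial\Gamma/\partial c\ne0$. Near it, $W$ is defined by the $n$ coordinates of $f^{m+s}(P)-f^m(P)$ in the chart $\ell=1$. Vary $c$ and the marked point $(p_1,\dots,p_{n-1},0)$, which keeps us in $\E$. The Jacobian matrix of the $n$ equations in these $n$ variables is triangular, with diagonal entries $(h^{m+s}-h^m)'(p_i)$ and $\partial\Gamma/\partial c$. These are nonzero, so $W$ is smooth at this point and only one component passes through it. Hence $Z_\tau$ is irreducible.

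Finally, $Z_\tau$ is locally cut out by one equation in the finite flat cover of Proposition \ref{fak}, and by the last assertion of that proposition it does not dominate $\End^n_d$. This gives its dimension.
\end{proof}

\begin{cor}
Suppose $d\ge\min\{n,3\}$. For all but finitely many $\tau$, a very general member of $Y_\tau$ has dynamically improper critical locus but is not post-critically finite.
\end{cor}

\begin{proof}
The maps with irreducible critical locus form a non-empty open set (\cite{IRS}; see \cite[\S5]{O}), which meets all but finitely many $Y_\tau$. An irreducible hypersurface containing a preperiodic point is dynamically improper \cite[Proposition 3.3]{O}. A post-critically finite map has infinitely many preperiodic critical points, by \cite[Theorem 5.1]{F03}, and Theorem \ref{thm2} excludes this.
\end{proof}

\section{Linear sections}\label{sec:linear}

Lemma \ref{lem1} follows from the two propositions of this section. For the first, the point is that $\X$ is a cone, so it meets every linear family of maps.

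\begin{propn}
The component $\X$ contains a marked skew product.
\end{propn}

\begin{proof}
Fix $X=(1,0,\dots,0)$. Consider the triples $(F,X,e)$ with $e_0=0$, $e\ne0$, and
\[
F=(ux_0^d,\ v_1x_1^d+c_1x_0^d,\ \dots,\ v_nx_n^d+c_nx_0^d),\qquad (u,v,c)\in\C^{2n+1}.
\]
They lie in $\E$. By its invariance, $\X$ contains the triples with $F=0$. Membership in $W$ is a condition on $(u,v,c)$ alone, which defines a set $W_1\subset\C^{2n+1}$.

We check that $W_1$ has codimension at least $n$. Let $y_{i,j}$ be the $i$th coordinate of $F^j(X)$. If $u\ne0$, then for each $i\ge1$ the pair $(v_i,c_i)$ must satisfy a nontrivial equation, of degree $d^{m+s-1}$ in $c_i$. If $u=0$, then for $i,j\ge1$ the coordinate $y_{i,j}$ is $c_i^{d^{j-1}}$ times a power of $v_i$. The set
\[
\{u=0,\ v_ic_i=0\text{ for all }i\}
\]
has codimension $n+1$. At any other point of $W_1$ with $u=0$, say with $v_1c_1\ne0$, we have $m\ge1$, and each of the $n-1$ other pairs $(v_i,c_i)$ satisfies a nontrivial equation. This proves the bound.

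By Proposition \ref{slice}, there is a codimension-$n$ component of $W_1$ whose points, with \emph{any} $e$, lie in $\X$. Take a general point $F$ of that component. It avoids the displayed set, and also the sets $W_1\cap\{u\ne0,\ v_i=c_i=0\}$, which have codimension at least $n+1$.

If $F$ defines a morphism, take $e=e_n$ and rescale $x_n$; we are done. If not, then after permuting $x_1,\dots,x_n$ we have either $u=0$ and $v_1c_1\ne0$, or $u\ne0$, $v_1=0$, and $c_1\ne0$. In both cases $y_{1,j}\ne0$ for all $j\ge1$, and hence $m\ge1$.

Now take $e=e_n$ and enlarge the family to
\[
F=(R(x_0,x_1),\ Q_2,\ \dots,\ Q_n),\qquad Q_i=v_ix_i^d+\kappa_ix_1^{d-1}x_i+c_ix_0^d.
\]
Here $R$ ranges over the pairs of binary forms of degree $d$ such that the second coordinate $\xi_j$ of $R^j(1,0)$ is nonzero for $1\le j\le m+s$. This family lies in $\E$ and contains the point of $\X$ just found. In it, $W$ is given by
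\[
R^{m+s}(1,0)=\lambda R^m(1,0)\text{ for some }\lambda,\qquad y_{i,m+s}=\lambda y_{i,m}\quad(2\le i\le n).
\]
The first condition does not hold identically on the irreducible hypersurface $\Res R=0$, as the example $R=x_0^{d-1}(x_0,x_0+x_1)$ shows. For fixed $R$, the $i$th equation does not hold identically on $v_i=0$, since there $y_{i,j}$ has degree $j-1$ in $\kappa_i$, with leading coefficient $c_i(\xi_1\cdots\xi_{j-1})^{d-1}$.

So $W$ has codimension at least $n$ in this family, and its part where $v_2\cdots v_n\Res R=0$ has codimension at least $n+1$. By Proposition \ref{slice}, $\X$ contains a member with $v_2\cdots v_n\Res R\ne0$. After rescaling $x_n$, this is a marked skew product.
\end{proof}

\begin{propn}\label{over}
If $\X$ contains a marked skew product of base type $\sigma_0$, then $\X$ lies over some $\sigma\ge\sigma_0$.
\end{propn}

\begin{proof}
By invariance under $\GL_n$, we may work with $X_0=(1,0,\dots,0)$ and $\ell=x_0$ throughout. Let $\B$ be the set of lifts $G$ for which $[X_0]$ has type at most $\tau$. The group $\GL_n$ acts transitively on $\P^{n-1}$ with connected stabilizers. So by Proposition \ref{fak}, $\B$ has one component $\B_\sigma$ for each $\sigma\le\tau$. It has codimension $n-1$, and is the closure of the set where $[X_0]$ has type $\sigma$.

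Write $Q=Q^*+cx_0^d$, where $Q^*$ has no $x_0^d$ term. The forms $Q^*$ allowed in a marked skew product make up an affine space $\mathcal{A}$. Among marked skew products, $W$ is given by $G\in\B$ and the equation $w_{m+s}=\lambda w_m$. Here $w_j$ is the last coordinate of $F^j(X_0,0)$, and $G^{m+s}(X_0)=\lambda G^m(X_0)$. As in Example \ref{skew}, this equation is monic in $c$. So the locus has pure codimension $n$ and is finite over $\B\times\mathcal{A}$, and each of its components surjects onto some $\B_\sigma\times\mathcal{A}$.

By Proposition \ref{slice}, one of the components through the given point lies in $\X$. Then $\X$ lies over the corresponding $\sigma$, and $\sigma_0\le\sigma$ because the given $G$ belongs to $\B_\sigma$.
\end{proof}

\section{Kummer theory}\label{sec:kummer}

Fix a base of type $\sigma$, a constant $\beta$, and a component $D$ of $\{\Gamma=0\}$. The field $\C(D)$ has degree $\deg_c\Gamma_D$ over $\C(B)$. Give $\C(B)$ the non-archimedean absolute value $|\psi|=2^{\deg\psi}$, and choose an extension to $\C(D)$. For $X\in\C^n\setminus\{0\}$ with $[X]\ne[X_0]$, evaluation at $X$ is a nonzero linear form $b(X)$ on $B$, so $|b(X)|=2$.

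\begin{propn}\label{size}
Let $X\in\C^n\setminus\{0\}$ and $w\in\C(D)$. Suppose $[X:w]$ is preperiodic under $F_{b,c}$, regarded as a map over $\C(D)$. Then $|w|\le2^{1/d}$. If $[X]\ne[X_0]$, then $|w^d+b(X)|<2$, and so $|w|=2^{1/d}$.
\end{propn}

\begin{proof}
If $|w|>2^{1/d}$ and $|w|\ge|c|$, then $w^d$ is the dominant term of $Q(X,w)$. The same is then true at every later iterate, so the orbit is infinite. Applying this to the preperiodic point $[X_1:w_1]=[X_1:c]$ gives $|c|\le2^{1/d}$, and the first claim follows.

Applying the first claim to the image point gives $|Q(X,w)|\le2^{1/d}<2$. The terms $c\ell^d$ and $\beta\ell^{d-2}w^2$ also have absolute value less than $2$, because $\beta=0$ if $d=2$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
Let $t=|\sigma|$; we may assume $t\ge2$. The points $[X_0],\dots,[X_{t-1}]$ are distinct, and any three distinct points impose independent conditions on forms of degree $d\ge2$. So the linear forms $b(X_1),\dots,b(X_{t-1})$ are pairwise non-proportional.

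By Proposition \ref{size}, $|w_1|=2^{1/d}$, so the ramification index of $\C(D)/\C(B)$ is at least $d$. By the same proposition, $(w_j/w_1)^d$ has the same residue as $b(X_j)/b(X_1)$ for $2\le j<t$. The residue field of $\C(B)$ is the function field of the projective space $\P(B)$. These $t-2$ ratios have simple zeros along distinct hyperplanes, so they generate a subgroup of order $d^{t-2}$ modulo $d$th powers. By Kummer theory, the residue degree is at least $d^{t-2}$. Hence $[\C(D):\C(B)]\ge d^{t-1}$.
\end{proof}

\section{Monodromy}\label{sec:monodromy}

In this section all bases are standard. Then $F_{0,c}$ is the product map $h\times\dots\times h\times g_c$, where
\[
g_c(w)=w^d+\beta w^2+c.
\]
We use two values of $\beta$, namely $0$ and $\beta_0$. If $d=2$, put $\beta_0=0$. If $d\ge3$, take $\beta_0\ne0$ so small that the following remains true for $\beta=\beta_0$:
\begin{equation}\label{eq:beta}
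\parbox{0.82\textwidth}{the roots $c$ of $g_c^s(0)$ are simple, and at each of them the cycle of $0$ contains no other critical point of $g_c$.}
\end{equation}
This holds for $\beta=0$ by Proposition \ref{gleason}. It persists because the roots and their cycles move continuously, with constant periods, while all critical points stay near $0$. Note that $g_c''(0)\ne0$ when $\beta=\beta_0$.

\begin{propn}\label{words}
Let $\omega$ be a sequence of $d$th roots of unity of type $\sigma$, and let $\rho$ be any type. There is a sequence $\kappa$ of $d$th roots of unity, of type at most $\rho$, such that the termwise product $\omega\kappa$ has type $\sigma\vee\rho$.
\end{propn}

\begin{proof}
Write $\sigma=(m_1,s_1)$, $\rho=(m_2,s_2)$, and $\sigma\vee\rho=(m',s')$. There are $d^{s_2}$ choices for the periodic part of $\kappa$. For a prime $q\mid s'$, call a choice \emph{$q$-bad} if the period of $\omega\kappa$ divides $s'/q$.

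If $s_2\mid s'/q$, then $s_1\nmid s'/q$, and no choice is $q$-bad. Otherwise $\gcd(s_2,s'/q)=s_2/q$, and the ratio of two $q$-bad choices has period dividing $s_2/q$. So there are at most $\sum_{q\mid s_2}d^{s_2/q}<d^{s_2}$ bad choices, and we may arrange that $\omega\kappa$ has period $s'$.

If $m'\ge1$, we also need the terms of $\omega\kappa$ with indices $m'-1$ and $m'-1+s'$ to differ, where indices start at $0$. This is automatic if $m_1>m_2$. If $m_2=m'$, we are free to choose $\kappa_{m'-1}$ so that it holds.
\end{proof}

The next result transfers the type of the fibre orbit to the base.

\begin{propn}\label{swap}
The following holds for all sufficiently small $\delta$. Take a standard base of type $\sigma$ and $\beta\in\{0,\beta_0\}$. Suppose that $F_{0,c}\in\X$, and let $\rho$ be the type of $0$ under $g_c$. Then $\X$ lies over some type $\sigma'\ge\sigma\vee\rho$.
\end{propn}

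\begin{proof}
For a polynomial $\phi$ of degree at most $d$, consider the map
\[
(z_1,\dots,z_{n-1},w)\longmapsto\Big(\frac{z_1^d-\phi(w)}{\delta},\ h(z_2),\ \dots,\ h(z_{n-1}),\ g_c(w)\Big).
\]
Mark the point $(p_1,\dots,p_{n-1},0)$, where $p_1\ne0$, and the kernel vector $dp_1^{d-1}\partial_w+\phi'(0)\partial_{z_1}$. Homogenizing gives a family in $\E$ with parameters $(\phi,c,p_1,\dots,p_{n-1})$. At $\phi=1$ it contains the given point, up to rescaling $e$.

In this family, $W$ confines each of $c,p_2,\dots,p_{n-1}$ to a finite set, and requires $p_1$ to be the first term of a solution of \eqref{eq:horse} with $\gamma_j=\phi(g_c^j(0))$. So $W$ has codimension $n$, and Proposition \ref{slice} applies.

Let $\omega$ be the itinerary of the given $p_1$, and choose $\kappa$ by Proposition \ref{words}. As $w$ runs over the orbit of $0$, the hyperplanes $\{\phi:\phi(w)=0\}$ are distinct. So there is a loop in their complement, based at $\phi=1$, with any prescribed winding numbers. Since $\kappa$ has type at most $\rho$, we may choose the loop so that continuation along it multiplies each $d$th root of $\gamma_j$ by $\kappa_j$.

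Only finitely many loops are needed for all possible $\beta$, $c$, and $\kappa$, and they do not depend on $\delta$. Take $\delta$ so small that Example \ref{horseshoe} applies along each of them. Then our loop lifts to a path of smooth points of the reduced preimage of $W$. This path stays in one irreducible component, hence in $\X$. It ends at a marked skew product whose $p_1$ has itinerary $\omega\kappa$, so its base type is $\sigma\vee\rho$. Now apply Proposition \ref{over}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3}]
Write $\sigma=(m_1,s_1)$ and suppose $\sigma\ne\tau$. Fix a standard base of type $\sigma$. For each $\beta\in\{0,\beta_0\}$, \eqref{eq:contains} gives a component $D\subset\X$. By Proposition \ref{swap} and the maximality of $\sigma$,
\begin{equation}\label{eq:max}
\text{if }\Gamma_D(0,c)=0,\text{ then $0$ has type at most $\sigma$ under }g_c.
\end{equation}
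Every point of $\X$ is a limit of points of $W^\circ$, so Proposition \ref{local} is available at these maps.

First take $\beta=0$, and let $c$ be a root of $\Gamma_D(0,c)$. The marked point of $F_{0,c}$ has type $\sigma$, by \eqref{eq:max}. The multipliers of its cycle are $0$ or of modulus greater than $1$. Proposition \ref{local}(a) gives $s_1=s$, and therefore $m_1<m$. If $0$ were strictly preperiodic under $g_c$, the cycle would avoid the critical locus, and Proposition \ref{local}(b) would give $m_1=m$. So $0$ is periodic for every such $c$.

We record a local formula, valid for both values of $\beta$. Suppose $b=0$ and $0$ has period $t\mid s$ under $g_{c_0}$. Since $g_c^t(w)=w_t+O(w^2)$, we have
\begin{equation}\label{eq:rigid}
w_{jt}=w_t+O(w_t^2)\qquad(j\ge1)
\end{equation}
for $c$ near $c_0$. By \eqref{eq:beta}, $w_t$ has a simple zero at $c_0$.

\emph{Case 1: $m_1\ge1$.} Keep $\beta=0$. The base orbit never returns to $[X_0]$, so $|w_j|=2^{1/d}$ in $\C(D)$ for all $j\ge1$. Hence the multiplier of the cycle in the fibre direction is non-constant on $D$. By Proposition \ref{local}(b), the marked point has type $\tau$ at a very general point of $D$.

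Since $m-1\ge m_1$, we have $X_{m+s-1}=X_{m-1}$. So on $D$, the functions $w_{m+s-1}$ and $w_{m-1}$ are different but have the same $d$th power. Thus $\Gamma_D$ divides $w_{m+s-1}-\zeta w_{m-1}$ for some $d$th root of unity $\zeta\ne1$.

Set $b=0$, and let $c_0$ be a root of $\Gamma_D$, at which $0$ has period $t\mid s$. There $w_{m+s-1}=w_{m-1}$, so both vanish and $t\mid m-1$. By \eqref{eq:rigid}, $w_{m+s-1}-\zeta w_{m-1}$ has a simple zero at $c_0$. So the roots of $\Gamma_D(0,c)$ are simple, and they are all roots of $w_s(0,c)$. This gives $\deg_c\Gamma_D\le d^{s-1}$, whereas Lemma \ref{lem2} gives $\deg_c\Gamma_D\ge d^{m_1+s-1}$, a contradiction.

\emph{Case 2: $m_1=0$.} Now take $\beta=\beta_0$ and the corresponding $D$. By Lemma \ref{lem2}, $D_0=\{w_s=0\}$ is an irreducible component of $\{\Gamma=0\}$. At a general point of $D_0$ the marked point is periodic, and $g_c'(w_j)\ne0$ for $0<j<s$ by Proposition \ref{size}. Since $g_c''(0)\ne0$, the hypotheses of Proposition \ref{local}(c) hold there. As $m\ge1$, it follows that $D\ne D_0$.

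So the least $k$ with $w_{k+s}=w_k$ on $D$ is positive. Since $X_{k+s-1}=X_{k-1}$, the polynomial $\Gamma_D$ divides
\[
\Psi=\Delta(w_{k+s-1},w_{k-1}),\qquad\text{where}\quad\Delta(x,y)=\frac{g_c(x)-g_c(y)}{x-y}.
\]
Note that $\Delta(x,x)=g_c'(x)$, and that $\Delta(x,y)=\frac12g_c''(0)(x+y)$ up to terms of higher order.

Set $b=0$, and let $c_0$ be a root of $\Gamma_D$. By \eqref{eq:max}, $0$ has some period $t\mid s$ there, so $w_{k+s-1}=w_{k-1}$. This point is critical, hence equal to $0$ by \eqref{eq:beta}, and $t\mid k-1$. By \eqref{eq:rigid}, $\Psi$ has a simple zero at $c_0$; this includes the case $k=1$, where $w_{k-1}\equiv0$.

As before, $\Gamma_D(0,c)$ divides $w_s(0,c)$, and now Lemma \ref{lem2} shows that they are equal. Some root has $t=s$, because $\sum_{t<s}d^{t-1}<d^{s-1}$. Hence $s\mid k-1$, and $\Psi$ vanishes on $D_0$ as well as on $D$. Then $\Gamma_Dw_s$ divides $\Psi$, so the zero of $\Psi$ at $c_0$ is not simple, a contradiction.
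\end{proof}

\section{The general member}\label{sec:general}

Choose a very general $G$. Then no critical point of $G$ is preperiodic, by Proposition \ref{fak}. Also, no multiplier of any cycle is a root of unity, since this is so for the $d$th power map. Complete $G$ to a base of type $\tau$. If $d\ge3$, take $\beta$ so large that the nonzero critical points of $w^d+\beta w^2$ have unbounded orbits.

By Lemma \ref{lem2}, $D=\{\Gamma=0\}$ is irreducible. Let $f_0$ be the map given by a very general point $(b,c)$ of $D$, and let $P_0=[X_0:0]$. Then $(f_0,P_0)\in Z_\tau$. The point $O=(0:\dots:0:1)$ is a critical fixed point of $f_0$.

\begin{propn}\label{two}
The only preperiodic critical points of $f_0$ are $P_0$ and $O$.
\end{propn}

\begin{proof}
A preperiodic critical point other than $O$ has the form $[X:w]$, with $[X]$ preperiodic under $G$ and $\partial_wQ(X,w)=0$. There are countably many such points, and they do not depend on $(b,c)$. So it suffices to show that only $P_0$ is preperiodic over $\C(D)$. Since $|w|\le1$, Proposition \ref{size} lets us assume $X=X_0$.

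Suppose $w\ne0$. Then $d\ge3$, and the image of $(X_0,w)$ is $(X_1,w_1+a)$, where $a=\beta w^2(1-2/d)$ is a nonzero constant. If $\tau=(0,1)$, then $c=0$, and the orbit is infinite by the choice of $\beta$. Otherwise $|w_1|=2^{1/d}$, and
\[
|Q(X_1,w_1+a)-w_2|=|w_1|^{d-1}>2^{1/d}.
\]
By Proposition \ref{size}, the orbit is again infinite.
\end{proof}

\begin{propn}\label{collide}
Let $(f_i,P_i)\in Z_\tau$ and $(f_i,P_i')\in Z_{\tau'}$, for a fixed type $\tau'$. If both sequences tend to $(f_0,P_0)$, then $P_i=P_i'$ for large $i$.
\end{propn}

\begin{proof}
The point $P_0$ is a fold point of $f_0$. By Proposition \ref{size}, no other point of its orbit is critical, and if $m\ge1$ the multiplier in the fibre direction is non-constant on $D$. So Proposition \ref{local} applies and gives $\tau'=\tau$. Both $f_i^m(P_i)$ and $f_i^m(P_i')$ are then the unique fixed point of $f_i^s$ near $f_0^m(P_0)$. This settles the case $m=0$.

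If $m\ge1$, local injectivity along the orbit gives $f_i(P_i)=f_i(P_i')$. Near a fold point, a map and its small perturbations are injective on their critical loci. So $P_i=P_i'$.
\end{proof}

It remains to perturb away the critical point $O$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose the theorem is false. There are countably many types, so for some $\tau'$ the triples $(f,P,P')$ with $(f,P)\in Z_\tau$, $(f,P')\in Z_{\tau'}$, and $P'\ne P$ dominate $Z_\tau$. Their closure $T$ in $Z_\tau\times\P^n$ surjects onto $Z_\tau$. By Propositions \ref{two} and \ref{collide}, the only point of $T$ above $(f_0,P_0)$ is $(f_0,P_0,O)$. Hence, whenever $(f_i,P_i)\to(f_0,P_0)$ in $Z_\tau$, the maps $f_i$ have critical points of type at most $\tau'$ that tend to $O$.

The germ of $Z_\tau$ at $(f_0,P_0)$ projects onto a germ of hypersurface in $\End^n_d$. This does not contain the line obtained by varying $c$, since $\Gamma$ is monic. So for small $\varepsilon\ne0$ it contains a map
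\[
f_\varepsilon=\big(G(x')+\varepsilon w^{d-1}x',\ w^d+\beta\ell^{d-2}w^2+c_\varepsilon\ell^d+b\big),
\]
with $c_\varepsilon\to c$ as $\varepsilon\to0$. In the chart $w=1$, where $O$ is the origin,
\[
f_\varepsilon(y)=\frac{\varepsilon y+G(y)}{1+O(\|y\|)}.
\]
The origin is an attracting fixed point with derivative $\varepsilon I$, and it is the only periodic point in a fixed neighbourhood. So along a sequence $\varepsilon\to0$, there are critical points $y_0\to0$ and a fixed $k\ge0$ whose orbits satisfy $y_k\ne0$ and $y_{k+1}=0$. Then $G(y_k)=-\varepsilon y_k$. Thus $[y_k]$ is a fixed point of $G$ on $\P^{n-1}$, and $\|y_k\|^{d-1}\asymp|\varepsilon|$.

Suppose $k=0$. Then $\varepsilon I+DG(y_0)$ is singular. The eigenvalues of $DG(y_0)$ are $-\varepsilon d$ and $-\varepsilon$ times the multipliers of $[y_0]$. So one of those multipliers is $1$, contrary to the choice of $G$.

Suppose $k\ge1$. Since $y_{j+1}=o(\|y_j\|)$, we have $\varepsilon=o(\|y_j\|^{d-1})$ for $j<k$. It follows that $[y_{j+1}]=[G(y_j)]+o(1)$ for $j<k$, and that $Df_\varepsilon(y_0)=DG(y_0)+o(\|y_0\|^{d-1})$. So any limit of $[y_0]$ is a critical point of $G$ whose $k$th image is fixed. This is again contrary to the choice of $G$.
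\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} M.~Arfeux and J.~Kiwi, \emph{Irreducibility of periodic curves in cubic polynomial moduli space}, Proc. Lond. Math. Soc. \textbf{127} (2023).

\bibitem{BDK} P.~Blanchard, R.~Devaney, and L.~Keen, \emph{The dynamics of complex polynomials and automorphisms of the shift}, Invent. Math. \textbf{104} (1991).

\bibitem{BEK} X.~Buff, A.~Epstein, and S.~Koch, \emph{Prefixed curves in moduli space}, Amer. J. Math. \textbf{144} (2022).

\bibitem{F03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003).

\bibitem{F14} N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of $\P^n$}, Algebra Number Theory \textbf{8} (2014); arXiv:1211.7198.

\bibitem{GTV} T.~Gauthier, J.~Taflin, and G.~Vigny, \emph{Sparsity of postcritically finite maps of $\P^k$ and beyond: a complex analytic approach}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{143} (2026), 1--96.

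\bibitem{GT} I.~Gorbovickis and J.~Taflin, \emph{Independence of multipliers in several variables complex dynamics}, preprint (2024).

\bibitem{IRS} P.~Ingram, R.~Ramadas, and J.~H. Silverman, \emph{Post-critically finite maps on $\P^n$ for $n\ge2$ are sparse}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{M93} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. \textbf{2} (1993).

\bibitem{M09} J.~Milnor, \emph{Cubic polynomial maps with periodic critical orbit, Part I}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem{O} M.~Olechnowicz, \emph{Dynamically improper hypersurfaces for endomorphisms of projective space}, arXiv:2206.10679.

\bibitem{R} R.~Ramadas, \emph{Moduli spaces of quadratic maps: arithmetic and geometry}, Int. Math. Res. Not. IMRN (2024).

\end{thebibliography}

\end{document}
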